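\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathcal B}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Z}{\mathcal Z}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Free groups and blowups of tori]{Free subgroups of symplectic mapping class groups of blowups of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smirnov proved that the smoothly trivial symplectic mapping class group $K$ of the one-point blowup of a non-resonant K\"ahler $4$-torus is not finitely generated. We show that $K$ contains a free group of infinite rank, all of whose finite nilpotent quotients extend to $K$. We allow any number of blowups and every irrational class. We also allow rational classes, provided that some exceptional curve is at least as large as the least positive period. For these, $K$ retracts onto the free group.
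\end{abstract}

\maketitle

\section{Main result}\label{s:main}

For a closed symplectic manifold $(M,\Omega)$, write $K(M,\Omega)$ for the kernel of $\pi_0\Symp(M,\Omega)\to\pi_0\Diff(M)$. Smirnov \cite{Sm1} showed that this group is not finitely generated for the one-point blowup of a $4$-torus whose symplectic class is \emph{non-resonant}, meaning that it pairs nontrivially with every nonzero integral class. His invariants are homomorphisms to $\zz_2$. They do not show that the group is non-abelian, or that it has an element of infinite order. Here we construct non-abelian invariants.

Let $X=\rr^4/L$ be a torus with a constant symplectic form $\omega$, and put $\kappa=[\omega]$. Call $\kappa$ \emph{rational} if it is a real multiple of an integral class, and \emph{irrational} otherwise. Let $J_0$ be a constant complex structure tamed by $\omega$. Let $\tilde X$ be the blowup of $(X,J_0)$ at distinct points $\xi_1=0,\xi_2,\dots,\xi_r$, with exceptional classes $e_i$. Let $\tilde\omega$ be a K\"ahler form on $\tilde X$, or more generally the sum of a K\"ahler form and the real part of a holomorphic $2$-form, such that
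\[
[\tilde\omega]=\kappa-\sum\lambda_ie_i,\qquad \lambda:=\lambda_1\ge\dots\ge\lambda_r>0 .
\]
Every such class with $\sum\lambda_i^2<\langle\kappa,\kappa\rangle$ occurs for a suitable $J_0$; see \cite{LMS,EV} and \S\,\ref{s:balls}. We assume that
\begin{equation}\label{small}
0<\langle\kappa,a\rangle\le\lambda\quad\text{for some }a\in H^2(X;\zz).
\end{equation}
This is automatic if $\kappa$ is irrational. If $\kappa$ is integral and indivisible, it says that $\lambda\ge1$.

\begin{theorem}\label{t:main}
If \eqref{small} holds, then $K=K(\tilde X,\tilde\omega)$ has a free subgroup $F$ of countably infinite rank with the following properties.
\begin{enumerate}
\item[(a)] Every homomorphism from $F$ to a finite nilpotent group extends to $K$.
\item[(b)] If $\kappa$ is rational, then $F$ is a retract of $K$.
\end{enumerate}
\end{theorem}

Let $\gamma_n$ denote the terms of the lower central series. Free nilpotent groups are residually finite, so (a) implies that
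\[
F/\gamma_nF\longrightarrow K/\gamma_nK\quad\text{is injective for every }n.
\]
In particular the abelianization of $K$ has infinite rank. This contains the theorem of \cite{Sm1}, because non-resonant classes are irrational. Every finite nilpotent group is a quotient of $K$, and in case (b) every countable group is. We do not know whether (b) holds for all irrational classes, and we prove nothing when \eqref{small} fails.

The proof does not use the family invariants of \cite{Sm1}. It has three steps.

\begin{enumerate}
\item[I.] We pass to a covering $W\cong T^3\times\rr$ of $X$, fibred by cylinders over a $2$-torus. If the fibres are holomorphic, the other holomorphic tori solve a quasilinear Beltrami system. The systems that have a solution through the origin, in a given homology class, form a wall of codimension two. These walls are disjoint, because the intersection form of $W$ vanishes. We show that the fundamental group of their complement has the nilpotent quotients of a free group, and that it is free if $\kappa$ is rational (\S\S\,\ref{s:tori}--\ref{s:walls}).

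\item[II.] Let $\J$ be the space of tame almost complex structures on $X$ for which none of the chosen classes of area at most $\lambda$ is represented by a holomorphic torus through the origin of $W$. Compactifying $W$ to a ruled surface turns families in $\J$ into families of Beltrami systems. This gives a homomorphism $\rho$ from $\pi_1\J$ to a free or free pro-$p$ group. Symplectomorphisms of $X$ that fix the origin and act trivially on homology change $\rho$ only by conjugation (\S\S\,\ref{s:rulings}--\ref{s:rho}).

\item[III.] After blowing down, $K$ acts on $\pi_1\J$, and the conjugating elements of Step II define a homomorphism on $K$. We evaluate it on the monodromy of families of complex tori (\S\S\,\ref{s:balls}--\ref{s:proof}).
\end{enumerate}

The generators of $F$ come from the construction in \cite{Sm1}: they are monodromies around loci where the blowup acquires a $(-1)$-torus. Such mapping classes were introduced by Shevchishin and Smirnov \cite{ShS}. The model for (b) is the theorem of Mess \cite{Me} that the Torelli group in genus two is free of infinite rank. Auroux and Smith \cite{AS} obtained free quotients of large finite rank in dimension six, for the product of $\tilde X$ with a surface of genus two and a perturbed product form. For $K3$ surfaces, infinite generation is due to Sheridan and Smith \cite{SS} and to Smirnov \cite{Sm2}. See Mu\~noz-Ech\'aniz \cite{ME} and Du \cite{Du} for more recent applications of family Seiberg--Witten theory to twists. The idea of studying curves in an almost complex torus through a nonlinear Cauchy--Riemann equation with an added counterterm goes back to Moser \cite{Mo}.

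\section{Small tori}\label{s:tori}

\begin{lemma}
There is a primitive sublattice $H\subset L$ of rank three such that $\omega(\Lambda^2H)$ is dense in $\rr$ if $\kappa$ is irrational, and equals $m\zz$ with $0<m\le\lambda$ if $\kappa$ is rational.
\end{lemma}
\begin{proof}
If $\kappa$ is rational, then $\omega=m(l^1\wedge l^2+d\,l^3\wedge l^4)$ in a suitable basis $l_i$ of $L$, with $m>0$ and $d\in\zz$. By \eqref{small}, $m\le\lambda$. Take the span of $l_1,l_2,l_3$.

Otherwise, in any basis, two of the numbers $\omega_{ij}=\omega(l_i,l_j)$ are independent over $\mathbb Q$. If they can be chosen with a common index, take the span of the three vectors involved. If not, we may assume that they are $\omega_{12}$ and $\omega_{34}$. The other four vanish, being rational multiples of both. Take the span of $l_1+l_3,l_2,l_4$.
\end{proof}

Put $W=\rr^4/H$, so that $H_2(W;\zz)=\Lambda^2H$. Forms and almost complex structures on $X$ will be pulled back to $W$ without change of notation. Let $\A$ be the open hemisphere of oriented planes in $H_\rr$ on which $\omega$ is positive. We identify it with the affine plane $\{\omega=1\}\subset\Lambda^2H_\rr$. A primitive class $\delta\in\Lambda^2H$ determines an oriented plane, which meets $H$ in a lattice $L_\delta$. Define
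\[
\Delta=\begin{cases}
\{\delta\in\Lambda^2H \text{ primitive}\mid 0<\omega(\delta)\le\lambda\}&\text{if $\kappa$ is irrational,}\\
\{\delta\in\Lambda^2H\mid \omega(\delta)=m\}&\text{if $\kappa$ is rational.}
\end{cases}
\]
This set is infinite. It is closed and discrete in $\A$, since $|\delta|\le\lambda\,|\delta/\omega(\delta)|$.

A constant complex structure $J$ tamed by $\omega$ determines a point $P(J)=H_\rr\cap JH_\rr$ of $\A$. If $P(J)=\delta\in\Delta$, then $(X,J)$ contains an elliptic curve through $0$ of class $\delta$, and $\kappa-\sum\lambda_ie_i$ is not positive on its strict transform. Thus $P(J_0)\notin\Delta$. For $Q\subset\Delta$ put
\[
F_Q=\pi_1(\A\setminus Q,P(J_0)).
\]
Choose a free basis $\{t_\delta\}$ of $F_\Delta$ consisting of loops around the points of $\Delta$. The map $F_\Delta\to F_Q$ kills the $t_\delta$ with $\delta\notin Q$ and sends the others to a basis.

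Call a constant symplectic form $\omega'$ \emph{fibred} if the kernel of $\omega'|_{H_\rr}$ is spanned by a primitive vector $v\in H$. Such forms are dense. Until the end of \S\,\ref{s:rho} we fix data $(\omega',Q,G)$ of one of two kinds.

\smallskip
\noindent\emph{Irrational case.} The set $Q\subset\Delta$ is finite. The form $\omega'$ is fibred, tames $J_0$, and is positive on $Q$. The group $G$ is the pro-$p$ completion of $F_Q$ for some prime $p$.

\smallskip
\noindent\emph{Rational case.} $\omega'=\omega$, $Q=\Delta$ and $G=F_\Delta$.

\smallskip
Choose $J_0$-complex linear coordinates $(z,u_0)$ on $\rr^4$ such that $z(v)=0$, $u_0(v)=2\pi i$, and $x=\re u_0$ vanishes on $H$. This is possible because $\omega'(v,J_0v)>0$ implies $J_0v\notin H_\rr$. We choose the sign of $v$ so that $x$ is independent of $\omega'$ up to a positive factor. Adding to $u_0$ an imaginary real-linear function of $z$, we get a coordinate $u$ with $u(H)=2\pi i\zz$. Then
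\[
W=T\times Z,\qquad T=\cc/z(H),\qquad Z=\cc/2\pi i\zz .
\]
We write $W_R=\{|x|\le R\}$.

The $\omega'$-positive planes in $H_\rr$ are the graphs of the functions
\[
\ell_\nu(z)=\nu\bar z-\bar\nu z,\qquad \nu\in\cc .
\]
Let $\nu_\delta$ and $\nu_0$ correspond to $\delta$ and $P(J_0)$, and write $\ell_\delta=\ell_{\nu_\delta}$. The hemispheres of $\omega$ and $\omega'$ meet in a convex set containing $Q$ and $P(J_0)$. This gives an identification
\[
F_Q=\pi_1(\cc\setminus\{\nu_\delta\}_{\delta\in Q},\nu_0).
\]
The torus $T_\delta=\cc/z(L_\delta)$ is a finite covering of $T$. In the rational case $T_\delta=T$ for all $\delta\in\Delta$, because $\omega|_{H_\rr}$ is the pullback of an area form on $T$ of total area $m$.

\section{Beltrami systems}\label{s:beltrami}

Fix $0<k<1$. The Beurling transform $\mathsf S$ on $T_\delta$ sends $f_{\bar z}$ to $f_z$ and kills constants. It is bounded on $L^q$ for $1<q<\infty$ and has norm one on $L^2$. Only finitely many tori $T_\delta$ occur. By interpolation, there is therefore $q>2$ such that $k\|\mathsf S\|_{L^q}<1$ on all of them.

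Let $C^3_b$ denote complex functions with bounded continuous derivatives up to order three. Let $\B$ be the set of triples $D=(a,b,c)$ with
\[
a,b\in C^3_b(W),\qquad \sup(|a|+|b|)<k,\qquad c\in L^q\bigl(T;C^3_b(Z)\bigr).
\]
It is a convex open subset of a Banach space. For $u=\ell_\delta+f$ with $\delta\in Q$ and $f\in W^{1,q}(T_\delta)$, put
\[
\Phi(D,u)=u_{\bar z}-a(z,u)\,u_z-b(z,u)\,\overline{u_z}-c(z,u)\ \in L^q(T_\delta).
\]
If this vanishes, we call $u$ a \emph{solution of $D$ of type $\delta$}. Its graph is a map $T_\delta\to W$ of class $\delta$. Let $V_\delta$ be the affine space of all $u=\ell_\delta+f$ with $u(0)=0$. Since $W^{1,q}\subset C^0$, the map $\Phi$ is of class $C^2$ on $\B\times V_\delta$.

Solutions are smooth if $D$ is smooth. Increasing $k$ and decreasing $q$ enlarges $\B$ but gives no new solutions of the old systems, since $g\mapsto g-a\mathsf Sg-b\overline{\mathsf Sg}$ is invertible for both exponents. We shall increase $k$ when necessary without comment.

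\begin{lemma}\label{l:proper}
There is a constant $C$, independent of $D$ and $\delta$, such that every solution of type $\delta$ satisfies $|\nu_\delta|+\|du\|_{L^q}\le C\|c\|$. The projection $\{\Phi=0\}\subset\B\times\bigsqcup_\delta V_\delta\to\B$ is proper.
\end{lemma}
\begin{proof}
The integral of the Jacobian $|u_z|^2-|u_{\bar z}|^2$ equals that of $\ell_\delta$, which is zero. So the equation gives $(1-k)\|u_{\bar z}\|_{L^2}\le C\|c\|$. This bounds $\nu_\delta$, which is the mean of $u_{\bar z}$. Now $u_z=\mathsf Su_{\bar z}-\bar\nu_\delta$, and $k\|\mathsf S\|_{L^q}<1$ gives the $L^q$ bound.

Let $D_j$ converge in $\B$ and have normalized solutions $u_j$. After passing to a subsequence, the type is constant and $u_j$ converges uniformly. Then $w=u_i-u_j$ satisfies $|w_{\bar z}|\le k|w_z|+\epsilon_{ij}$ with $\|\epsilon_{ij}\|_{L^q}\to0$. Hence $u_j$ converges in $W^{1,q}$.
\end{proof}

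We recall the similarity principle \cite{BN,AIM}. Suppose that $w\in W^{1,q}$ satisfies
\begin{equation}\label{sim}
|w_{\bar z}|\le k|w_z|+A|w|,\qquad A\in L^q .
\end{equation}
Then $w$ is locally the product of a nowhere vanishing continuous function and a holomorphic function of a quasiconformal coordinate. So either $w\equiv0$, or its zeros are isolated and have positive index. On a torus the indices add up to zero. Thus a solution of \eqref{sim} on a torus vanishes either everywhere or nowhere.

\begin{lemma}\label{l:unique}
Let $u,u'$ be solutions of the same system. If $u-u'$ takes a value in $2\pi i\zz$, then it is constant and the types agree. The graph of every solution is embedded in $W$. At a solution in $V_\delta$, the derivative of $\Phi(D,\cdot)\colon V_\delta\to L^q(T_\delta)$ is an injective Fredholm operator of index $-2$.
\end{lemma}
\begin{proof}
The function $w=e^{u-u'}-1$ descends to a common finite covering of $T_\delta$ and $T_{\delta'}$. The coefficients of $D$ are Lipschitz on $Z$, and $\re(u-u')$ is bounded. Subtracting the two equations therefore gives \eqref{sim}, with $A$ a multiple of $|u'_z|+\|c(z,\cdot)\|_{C^1}$. This proves the first claim.

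If the graph of $u$ is not embedded, then $u(\cdot+\mu)-u$ takes a value in $2\pi i\zz$ for some $\mu\in z(H)\setminus z(L_\delta)$. By the first claim this difference is constant, and so equals its mean $\ell_\delta(\mu)$. But then $(\mu,\ell_\delta(\mu))\in H$ belongs to $L_\delta$, a contradiction.

The operator $\partial_{\bar z}$ maps the functions vanishing at $0$ isomorphically onto the functions of mean zero. The derivative of $\Phi$ is the composition of this operator with the invertible operator $g\mapsto g-a\mathsf Sg-b\overline{\mathsf Sg}$, plus a compact term. So its real index is $-2$. An element of its kernel satisfies \eqref{sim} and vanishes at $0$, so it is zero.
\end{proof}

\section{The complement of the walls}\label{s:walls}

The functions in $V_\delta$ with embedded graph form an open set. Let $U_\delta$ be the component that contains $\ell_\delta$. There may be other components, made of braided tori as in \cite{FS}, and we disregard them. Define
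\[
\Z_\delta=\{D\in\B\mid D\text{ has a solution in }U_\delta\},\qquad
\B^\circ=\B\setminus\bigcup_{\delta\in Q}\Z_\delta .
\]

\begin{lemma}\label{l:braid}
$U_\delta$ is simply connected.
\end{lemma}
\begin{proof}
Let $n$ be the degree of $T_\delta\to T$. If $n=1$, then $U_\delta=V_\delta$. Suppose that $n>1$. An embedded graph defines a map from $T$ to the space $\mathrm{Conf}$ of $n$-element subsets of $Z\cong\cc^*$. This space is aspherical. Its fundamental group is the subgroup of the braid group $B_{n+1}$ that fixes the strand at the origin of $\cc$. Let $\tau$ be the braid that rotates $n$ equally spaced points through $2\pi/n$.

For $\ell_\delta$, all the subsets are cosets of $\frac{2\pi i}{n}\zz$. So the image of $\pi_1T$ is generated by some $\tau^j$, and $j$ is prime to $n$ because $T_\delta$ is connected. The fundamental group of $\mathrm{Map}(T,\mathrm{Conf})$ at this map is the centralizer of $\tau^j$. For $j$ prime to $n$, the centralizer of $\tau^j$ in $B_{n+1}$ is generated by $\tau$; see \cite{BDM} and \cite[\S\,3]{GW}.

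Now allow $f$ to be merely continuous, and drop the condition $u(0)=0$. By smoothing, this replaces $U_\delta$ with a space weakly equivalent to $U_\delta\times\cc$. That space covers a component of $\mathrm{Map}(T,\mathrm{Conf})$. The loop $\tau^l$ lifts to the path $\ell_\delta+2\pi i\,lt/n$, $0\le t\le1$, which is closed only for $l=0$.
\end{proof}

\begin{lemma}\label{l:walls}
The sets $\Z_\delta$ form a locally finite family of disjoint closed $C^2$ submanifolds of codimension two. Each is connected and simply connected.
\end{lemma}
\begin{proof}
For $u\in U_\delta$, let $\epsilon(u)$ be the minimum of $1$ and the least distance between two points of the graph in one fibre. Let $\chi$ be a smooth function equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For $g\in L^q(T_\delta)$ put
\[
c_{u,g}(z,w)=\sum_{z'}g(z')\,\chi\bigl(\operatorname{dist}(w,u(z'))/\epsilon(u)\bigr),
\]
where $z'\in T_\delta$ runs over the preimages of $z$. This element of $L^q(T;C^3_b(Z))$ is continuous in $(u,g)$, is linear in $g$, and restricts to $g$ on the graph of $u$. So the derivative of $\Phi$ in $c$ has a bounded right inverse, and
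\[
\mathcal U=\{(D,u)\in\B\times U_\delta\mid\Phi(D,u)=0\}
\]
is a $C^2$ manifold.

By Lemma \ref{l:unique}, $\mathcal U\to\B$ is an injective immersion of codimension two, and different classes have disjoint images. A limit of solutions in $U_\delta$ has embedded graph, and so lies in $U_\delta$. Lemma \ref{l:proper} now shows that the immersion is proper and that the family is locally finite. Finally, $\mathcal U\to U_\delta$ has convex fibres and the continuous section $u\mapsto((0,0,c_{u,u_{\bar z}}),u)$. So it is a homotopy equivalence, and Lemma \ref{l:braid} applies.
\end{proof}

Embed $\cc$ in $\B$ by $\nu\mapsto(0,0,\nu)$. Integrating the equation $u_{\bar z}=\nu$ shows that $\cc$ meets $\Z_\delta$ only at $\nu_\delta$. The intersection is transverse, since the constants are complementary to the image of $\partial_{\bar z}$.

\begin{lemma}\label{l:retract}
The natural map $F_Q\to G$ extends uniquely to a homomorphism $\pi_1(\B^\circ,\nu_0)\to G$.
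\end{lemma}
\begin{proof}
\emph{Irrational case.} The walls are simply connected and hence co-orientable. The Thom isomorphism \cite{Ee} and the contractibility of $\B$ show that $\B^\circ$ is connected and that
\[
H_1(\B^\circ)=\bigoplus_\delta H_0(\Z_\delta)=\zz^Q,\qquad H_2(\B^\circ)=\bigoplus_\delta H_1(\Z_\delta)=0 .
\]
The first group is generated by meridians. So $F_Q\to\pi_1\B^\circ$ is an isomorphism on $H_1$ and is onto on $H_2$. By Stallings' theorem \cite{St}, such a homomorphism induces isomorphisms modulo every $\gamma_n$. The claim follows because $G$ is an inverse limit of nilpotent groups.

\emph{Rational case.} We show that $\cc\setminus\{\nu_\delta\}\to\B^\circ$ is a homotopy equivalence. Here $T_\delta=T$ and $U_\delta=V_\delta$. Put $E=L^q(T)$, and identify $g\in E$ with $(0,0,g)\in\B$. The set $E^\circ=E\cap\B^\circ$ consists of the functions whose mean is not one of the $\nu_\delta$. It retracts by deformation onto $\cc\setminus\{\nu_\delta\}$. Consider
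\[
Y=\{(t,D,g)\in[0,1]\times\B\times E\mid tD+g\notin\B^\circ\}.
\]
By Lemmas \ref{l:proper} and \ref{l:unique}, this is a closed $C^2$ submanifold, parametrized by
\[
(t,D,u)\longmapsto(t,D,\Phi(tD,u)),\qquad u\in\textstyle\bigsqcup_\delta V_\delta .
\]
In this parametrization $\partial_t$ is the vector field $(1,0,\eta)$, where
\[
\eta=-a(z,u)\,u_z-b(z,u)\,\overline{u_z}-c(z,u).
\]
Lemma \ref{l:proper}, applied to $tD+g$, gives $\|\eta\|<C(1+\|c\|+\|g\|)$.

Extend $\eta$ to a locally Lipschitz $E$-valued function on the whole space, with the same bound. To do so, extend it in submanifold charts near $Y$, take zero away from $Y$, and patch with a locally Lipschitz partition of unity. By the bound, the flow of $(1,0,\eta)$ exists for all $t\in[0,1]$. It preserves $Y$. So it gives a homeomorphism
\[
\B\times E^\circ\longrightarrow\{(D,g)\mid D+g\in\B^\circ\}\cong\B^\circ\times E,
\]
where the last identification is $(D,g)\mapsto(D+g,g)$. On $\{0\}\times E^\circ$ the flow is an isotopy of $E^\circ$ that starts at the identity. Therefore the inclusion $E^\circ\to\B^\circ$ is a homotopy equivalence.
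\end{proof}

By uniqueness, this homomorphism is unaffected by increasing $k$.

\section{Rulings}\label{s:rulings}

We use two known results.

\begin{theorem}[McDuff \cite{McD}; see also \cite{We}]\label{t:mcduff}
Let $(M,\Omega)$ be a closed minimal symplectic $4$-manifold with $b_1>0$ that contains an embedded symplectic sphere of square zero. For every $\Omega$-tame $J$, the images of the non-constant $J$-holomorphic spheres are the fibres of a smooth fibration of $M$. They are homologous to the given sphere, and the fibration depends continuously on $J$.
\end{theorem}

\begin{theorem}[Liu \cite{Liu}, Ohta--Ono \cite{OO}]\label{t:liu}
A closed minimal symplectic $4$-manifold with $\langle c_1,[\Omega]\rangle>0$ is either $\cc P^2$ or contains an embedded symplectic sphere of square zero.
\end{theorem}

We interpolate between almost complex structures in S\'evennec's chart \cite{Au}, writing $J=J_0(1+N)(1-N)^{-1}$ with $N$ antilinear for $J_0$. If $\Omega$ tames $J_0$, then it tames $J$ exactly when
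\[
\Omega\bigl((1-N)y,J_0(1+N)y\bigr)>0\quad\text{for all }y\ne0 .
\]
The left side is concave in $N$. So the structures tamed by any given form that tames $J_0$ make up a convex set in this chart.

Let $\K$ be the set of $\omega'$-tame structures on $W$ that equal $J_0$ outside a compact set. The manifold $(W,J_0)$ is a flat $\cc^*$-bundle over $T$, with fibre coordinate $e^{u_0}$ and unitary holonomy. Adding sections $\Sigma_\pm$ at $x=\pm\infty$ gives a ruled surface $M$.

We have $\omega'=\sigma+dx\wedge\theta$, where $\sigma$ is a constant area form on $T$ and $\theta$ is a constant $1$-form. Choose a function $\psi(x)$ with $0<\psi'\le1$, equal to $x$ on a large interval and to $\mathrm{const}\mp e^{\mp2x}$ near $\pm\infty$. The form
\begin{equation}\label{cap}
\sigma+d\psi\wedge\theta=\psi'\omega'+(1-\psi')\sigma
\end{equation}
extends smoothly over $\Sigma_\pm$ and tames $J_0$ on $M$. It tames any given compact family in $\K$ if the interval is large enough. So Theorem \ref{t:mcduff} applies. By positivity of intersections, each holomorphic sphere meets each of $\Sigma_\pm$ once and transversally. We call the resulting foliation of $W$ by cylinders the \emph{ruling} of $J\in\K$. It is \emph{standard} on a region if there $J=J_0$ and the leaves are fibres of $z$.

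Now let $\phi$ be a symplectomorphism of $(X,\omega)$ that fixes $0$ and acts trivially on $L$. Its lift to $W$ fixing $0$, also written $\phi$, commutes with the deck transformations of $W\to X$. Put $J_1=\phi^*J_0$. Fix an $\omega$-tame structure $J^+$ on $W$ that equals $J_0$ near $x=-\infty$ and $J_1$ near $x=+\infty$. Fix $J^-$ in the same way, with the ends exchanged. Compactify each $J_0$-end as in $M$, and each $J_1$-end by transporting the same compactification with $\phi$. We get closed almost complex manifolds $M^\pm$, each with two holomorphic tori $\Sigma_\pm$ of square zero.

\begin{lemma}\label{l:mixed}
If $\omega'$ is close enough to $\omega$, then $M^\pm$ is fibred by holomorphic spheres that meet each of $\Sigma_\pm$ once and transversally. Thus $J^\pm$ has a ruling.
\end{lemma}
\begin{proof}
The form $\phi^*\omega'-\omega'$ is exact on $X$ and depends linearly on $\omega'-\omega$. So it equals $d\alpha$, where $\alpha$ is a form on $X$ that tends to zero in $C^1$ as $\omega'\to\omega$. Let $\chi$ be a fixed function on $W$, equal to $0$ near the $J_0$-end and to $1$ near the $J_1$-end. Then $\omega'+d(\chi\alpha)$ tames $J^\pm$ when $\omega'$ is close to $\omega$. Modifying it at the ends as in \eqref{cap} gives a taming form $\Omega$ on $M^\pm$.

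We have $\pi_1M^\pm=H/\zz v$, and the Euler characteristic is zero. So $b_1=b_2=2$. Let $A$ be a $2$-cycle formed by a cylinder in the class $v$ and normal discs to $\Sigma_-$ and $\Sigma_+$. Then $A\cdot\Sigma_\pm=1$. Hence $A$ and $\Sigma_-$ are a basis of $H_2$ modulo torsion, and $\Sigma_+$ is homologous to $\Sigma_-$ modulo torsion.

The forms $dz\wedge du_0$ and $\phi^*(dz\wedge du_0)$ trivialize the canonical bundle of $(W,\omega)$. Each has a simple pole at the end where it is holomorphic. If $\mu$ is the winding number of their ratio along $v$, then $c_1(A)$ is $2+\mu$ on one of the manifolds $M^\pm$ and $2-\mu$ on the other. Also $c_1(\Sigma_-)=0$. So, modulo torsion, $c_1$ is dual to $(2\pm\mu)[\Sigma_-]$.

Consider the manifold on which the coefficient is $2+|\mu|$. It is minimal, because $c_1$ does not take the value $1$, and it has $\langle c_1,[\Omega]\rangle>0$. By Theorem \ref{t:liu} it contains a symplectic sphere $\Sigma$ of square zero. Then $2=c_1(\Sigma)=(2+|\mu|)\,\Sigma\cdot\Sigma_-$, so $\mu=0$. The argument therefore applies to both manifolds and gives $\Sigma\cdot\Sigma_\pm=1$. Now use Theorem \ref{t:mcduff}.
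\end{proof}

\begin{lemma}\label{l:straight}
Consider a compact family in $\K$, or one of the structures $J^\pm$, and an end near which it equals $J_0$. Far along this end the leaves are transverse to the level sets of $x$. The rulings can be made standard near this end by an arbitrarily small change of the structures. Both the structures and their rulings remain unchanged on any prescribed compact set.
\end{lemma}
\begin{proof}
Near $\Sigma_\pm$ the leaves are graphs $z=z_0+f(z_0,u_0)$, where $f$ and its derivatives are $O(e^{-|x|})$. This gives the first claim. Multiply $f$ by a function of $x$ that drops from $1$ to $0$ on $R\le|x|\le R+1$. On this region define a new structure as follows. On $\ker du_0$ it equals $J_0$. On the tangent planes of the new leaves it is the structure for which $du_0$ is complex linear. It agrees with $J_0$ wherever the leaves are $J_0$-holomorphic, and it differs from $J_0$ by $O(e^{-R})$. The new leaves close up to holomorphic spheres, so they form the new ruling.
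\end{proof}

\section{The homomorphism $\rho$}\label{s:rho}

A \emph{ruled piece} is a compact domain $C\subset W$ with $0$ in its interior, together with a positively oriented almost complex structure $J$ and a foliation of $C$ by $J$-holomorphic annuli, such that:
\begin{enumerate}
\item[(P1)] there is a \emph{trivialization}, that is, an orientation-preserving diffeomorphism $\Psi\colon C\to W_R$ for some $R$ that fixes $0$, induces the identity on $\pi_1=H$, and takes leaves to fibres of $z$;
\item[(P2)] near $\partial C$ there is a defining function $h$ such that $dh\circ J$ is closed;
\item[(P3)] $C$ contains no $J$-holomorphic torus through $0$ of class $\pm\delta$ with $\delta\in Q$.
\end{enumerate}

The structure $\Psi_*J$ preserves the vertical planes. So at each point, the real-linear maps $\cc\to\cc$ with complex graph form an affine plane. Its direction consists of the maps that are complex linear for the induced structures on base and fibre, and the nonzero ones have positive determinant. Hence a graph is holomorphic exactly when
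\[
u_{\bar z}=au_z+b\overline{u_z}+c,
\]
for unique smooth functions $a,b,c$ on $W_R$ with $|a|+|b|<1$. Extend these to smooth functions on $W$ with bounded derivatives of all orders $\ge0$ and with $\sup(|a|+|b|)<1$. For $k$ close to $1$ we obtain $D\in\B$.

\begin{lemma}\label{l:piece}
We have $D\in\B^\circ$. A family of ruled pieces over a finite complex $S$ determines a homotopy class of maps $S\to\B^\circ$. This class does not change if the pieces are replaced by larger ruled pieces with the same structures and leaves.
\end{lemma}
\begin{proof}
Suppose that $D$ has a solution in $V_\delta$, and let $\Gamma$ be its graph. Transport $J$ and $h$ by $\Psi$. Let $Y$ be a component of a level set of $h$, close to $\partial W_R$ and transverse to $\Gamma$. The curve $\Gamma\cap Y$ bounds a part of $\Gamma$, and $H^1(W;\rr)\to H^1(Y;\rr)$ is an isomorphism. So the closed form $dh\circ J$ has integral zero over $\Gamma\cap Y$. But $\Gamma$ is holomorphic near $Y$, so this form has a constant nonzero sign along the curve. Hence $\Gamma\cap Y$ is empty. As $\Gamma$ is connected and contains $0$, it lies in $W_R$. This contradicts (P3).

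The extensions of $(a,b,c)$ form a convex set, and $R$ can be changed by rescaling. For fixed $R$, any two trivializations differ by a fibre-preserving diffeomorphism of $W_R$. We claim that the group of these is weakly contractible. It fibres over the identity component of $\Diff(T,0)$, which is contractible \cite{EE}. The fibre consists of the null-homotopic maps $g$ from $T$ to the identity component of the diffeomorphism group of the annulus such that $g(0)$ fixes $0$. That identity component is homotopy equivalent to the circle of rotations, by \cite{Sma}. So the space of null-homotopic maps is also equivalent to this circle, and the condition at $0$ leaves a weakly contractible space. Thus trivializations can be chosen in families, uniquely up to homotopy.

Finally, a larger piece is obtained by attaching two bundles of annuli. A trivialization extends over these, and then a system for the larger piece is also one for the smaller.
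\end{proof}

Let $\J$ be the space of $\omega$-tame structures $J$ on $X$ such that no $J$-holomorphic map from a torus to $W$ passes through $0$ and represents a class in $\Delta$. A constant tame structure $J$ lies in $\J$ exactly when $P(J)\notin\Delta$. Let $\J'\subset\J$ consist of the structures that are also tamed by $\omega'$.

Consider a family $J_s$ in $\J'$ over a finite complex $S$. A \emph{truncation} is a family $J'_s\in\K$ with $J'_s=J_s$ on $W_R$, where $R$ is large in the following sense. By the monotonicity lemma and the periodicity of $J_s$, a connected holomorphic curve that runs from $0$ to $\partial W_R$ has $\omega'$-area at least a fixed multiple of $R$. We require this lower bound to exceed $\max_Q\omega'(\delta)$. Then $J'_s$ has no holomorphic torus through $0$ of class $\delta\in Q$. The class $-\delta$ is excluded because its area is negative.

For $R'$ much larger than $R$, the domain $W_{R'}$ with the ruling of $J'_s$ is a ruled piece. Indeed, by Lemma \ref{l:straight} it is an annulus bundle whose boundary fibration is close to the standard one, which gives (P1). For (P2) take $h=|x|-R'$.

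Truncations exist, and any two are joined by interpolation. So Lemma \ref{l:piece} attaches to $J_s$ a well-defined homotopy class of maps $S\to\B^\circ$. At the base point $J_0$ we use the constant truncation, the identity trivialization and the constant extension, which give $D=\nu_0$. Combining this with Lemma \ref{l:retract}, we obtain a homomorphism
\[
\rho\colon\pi_1(\J',J_0)\longrightarrow G .
\]

\begin{lemma}\label{l:linear}
If $J_s$ is a based loop of constant structures in $\J'$, then $\rho(J_s)$ is the image in $G$ of the loop $P(J_s)$.
\end{lemma}
\begin{proof}
Choose truncations invariant under translation by $H_\rr$. The vector fields $v$ and $J'_sv$ commute, and $dx(J'_sv)\neq0$. They span a foliation by holomorphic cylinders that is standard at infinity, so this is the ruling. There is a trivialization that commutes with $H_\rr$ and is the identity on $\{x=0\}$. We may therefore take $D_s$ to depend only on $x$.

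Let $\nu_s$ correspond to $P(J_s)$. The function $\ell_{\nu_s}$ satisfies the equation of $D_s$ and that of $(0,0,\nu_s)$. Hence it satisfies the equation of any convex combination $D$ of the two. It suffices to show that $D\in\B^\circ$.

Suppose that $u=\ell_\delta+f\in V_\delta$ is a solution of $D$. Since $D$ depends only on $x$, so is $\ell_\delta+f(\cdot+\epsilon)+it$ for all $\epsilon\in\cc$ and $t\in\rr$. The real part of $f(\cdot+\epsilon)-f$ has mean zero, so for some $t$ the two solutions agree at a point. By Lemma \ref{l:unique} they coincide. Thus $df$ is invariant under translations, and $f=0$. Now $w=\ell_\delta-\ell_{\nu_s}$ satisfies $|w_{\bar z}|\le k|w_z|$, while $|w_{\bar z}|=|w_z|=|\nu_\delta-\nu_s|$. So $\nu_s=\nu_\delta$, contrary to $J_s\in\J$.
\end{proof}

\begin{lemma}\label{l:inv}
Let $\phi$ be a symplectomorphism of $(X,\omega)$ that fixes $0$ and acts trivially on $L$. Let $J_s$ be a family in $\J$ over a finite complex $S$. If $\omega'$ is close enough to $\omega$, then $J_s$ and $\phi_*J_s$ define homotopic maps $S\to\B^\circ$.
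\end{lemma}
\begin{proof}
Take $\omega'$ so close to $\omega$ that Lemma \ref{l:mixed} applies and that both $\omega'$ and $\phi^*\omega'$ tame $J_0$, $J_1$, $J^\pm$ and all $J_s$. Truncate $J_s$ by interpolating with $J_0$. The resulting structures $J'_s$ are tamed by both forms. Choose $R$ so large that $\phi(W_R)$ contains the domain on which a truncation of $\phi_*J_s$ must agree with $\phi_*J_s$. Let $C=W_{R'}$ be a ruled piece for $J'_s$.

By Lemma \ref{l:straight}, we may change $J'_s$ outside $C$ so that its ruling is standard for $|x|\ge R''$, where $R''>R'$. We may also make the rulings of $J^\pm$ standard near their $J_0$-ends. These changes can be taken small enough to preserve tameness for both forms.

Deck transformations of $W\to X$ commute with $\phi$ and extend over both compactifications. They preserve $J_0$, $J_1$, both forms, and the foliation by fibres of $z$. After applying them, we may assume that $J^+$ is standard for $x\le R''+1$ and that $J^-$ is standard for $x\ge-R''-1$. Define
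\[
\hat J_s=\begin{cases}J^-&\text{for }x\le-R'',\\ J'_s&\text{for }|x|\le R'',\\ J^+&\text{for }x\ge R''.\end{cases}
\]
The three rulings fit together into a foliation by $\hat J_s$-holomorphic cylinders.

The structure $\hat J_s$ is tamed by $\phi^*\omega'$ and equals $J_1$ at infinity. So $\phi_*\hat J_s$ is a truncation of $\phi_*J_s$. The images of the cylinders under $\phi$ close up to holomorphic spheres in $M$, and hence form the ruling of $\phi_*\hat J_s$. Thus $\phi(C)$ is a ruled piece inside the ruled piece used to define the map for $\phi_*J_s$. With the trivialization $\Psi\circ\phi^{-1}$, it gives the same system as $C$ does with $\Psi$. Apply Lemma \ref{l:piece}.
\end{proof}

In the rational case $\omega'=\omega$, so Lemmas \ref{l:mixed} and \ref{l:inv} hold without any condition.

\section{Balls and monodromy}\label{s:balls}

Let $\M$ be the contractible manifold of constant complex structures tamed by $\omega$. For $J\in\M$ write $\omega=\omega_J+\sigma_J$, where $\omega_J$ is the $(1,1)$-part, and put $\kappa_J=[\omega_J]$. Let $\tilde X_J$ be the blowup of $(X,J)$ at the points $\xi_i$. Let $\M_\lambda$ be the set of $J$ for which $\kappa_J-\sum\lambda_ie_i$ is a K\"ahler class on $\tilde X_J$. It contains $J_0$, and it is open by the stability theorem \cite{KS}.

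For $J\in\M_\lambda$, adding $\sigma_J$ to a K\"ahler form gives a taming form on $\tilde X_J$ in the class $[\tilde\omega]$. The taming forms in this class make up a convex set, and the family $\tilde X_J$ is smoothly trivial over $\M$. As in \cite{Sm1}, Moser's argument therefore assigns to each based loop in $\M_\lambda$ a monodromy in $K$. By \S\,\ref{s:tori}, $P$ maps $\M_\lambda$ to $\A\setminus\Delta$. In particular $\M_\lambda\subset\J$.

\begin{lemma}\label{l:onto}
$P_*\colon\pi_1(\M_\lambda,J_0)\to F_\Delta$ is onto.
\end{lemma}
\begin{proof}
Let $\M'\supset\M_\lambda$ be the open set where $\langle\kappa_J,\kappa_J\rangle>\sum\lambda_i^2$. Call $J$ generic if no nonzero integral class has type $(1,1)$. The non-generic structures form a countable union of complex hypersurfaces, which contains $P^{-1}(\Delta)$. For generic $J$, the only curves on $\tilde X_J$ are the exceptional ones. By \cite{DP}, the K\"ahler cone of a K\"ahler surface is a component of the set of real $(1,1)$-classes that have positive square and are positive on all curves. So every generic $J\in\M'$ lies in $\M_\lambda$; compare \cite{LMS,EV}.

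The set $\M^c$ of $\omega$-compatible structures lies in $\M'$. The map $P\colon\M^c\to\A$ is a bundle whose fibre is a product of two half-planes: one chooses complex structures on a plane and on its $\omega$-orthogonal. Moreover, $J_0$ is joined to $\M^c$ inside $\M'$. Indeed, $\omega$ is self-dual for the flat metric $\omega_{J_0}(\cdot,J_0\cdot)$. Moving $J_0$ in the twistor sphere towards the direction of $\omega$ increases $\langle\kappa_J,\kappa_J\rangle$.

By general position, every element of $F_\Delta$ is thus represented by a based loop in $\M'\setminus P^{-1}(\Delta)$. We can perturb this loop so that it is generic outside a neighbourhood of $J_0$ contained in $\M_\lambda$.
\end{proof}

Let $B(t)=\{\pi|\zeta|^2\le t\}\subset\cc^2$. The next lemma is a version with parameters of a known construction \cite{MP,Ec}.

\begin{lemma}\label{l:balls}
There are, depending smoothly on $J\in\M_\lambda$, a symplectic form $\Omega_J$ on $X$ of class $\kappa$ that tames $J$, and an embedding $\iota_J$ of a neighbourhood of $\bigsqcup B(\lambda_i)$ into $X$. The embedding is $J$-holomorphic and $\Omega_J$-symplectic, and sends the centres to the points $\xi_i$.
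\end{lemma}
\begin{proof}
Put $dd^c=\frac i{2\pi}\partial\bar\partial$, and use unitary linear coordinates $\zeta$ centred at each $\xi_i$. For small $\eta>0$ the class $\kappa_J-\sum(\lambda_i+3\eta)e_i$ contains a K\"ahler form $\Theta$. Away from the points $\xi_i$, it differs from $\omega_J$ by $dd^c$ of a function, and it dominates a positive multiple of $\omega_J$. Near $\xi_i$ it equals $dd^c\varphi$, where
\[
\varphi=(\lambda_i+3\eta)\log|\zeta|^2+O(1).
\]

Near $\xi_i$ write $\sigma_J=d\alpha$, where $\alpha$ has linear coefficients. Choose a cutoff function $\chi$, equal to $1$ near $\xi_i$, with $|\zeta|\,|d\chi|$ uniformly small. Replace $\sigma_J$ by
\[
\sigma_J-d(\chi\alpha)=(1-\chi)\sigma_J-d\chi\wedge\alpha .
\]
The first term on the right has no $(1,1)$-part and the second is small. So the sum of this form and $\Theta$ tames $J$. It equals $dd^c\varphi$ on a small ball $U$ about $\xi_i$.

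Let $\varphi'$ be a smooth radial strictly plurisubharmonic function on $\cc^2$ that equals $\pi|\zeta|^2$ on $B(\lambda_i+\eta)$ and is $(\lambda_i+2\eta)\log|\zeta|^2+O(1)$ at infinity. Put
\[
\varphi'_\epsilon(\zeta)=\varphi'(\zeta/\epsilon)+(\lambda_i+2\eta)\log\epsilon^2-A .
\]
For large $A$ and all small $\epsilon$, we have $\varphi'_\epsilon<\varphi-1$ near $\partial U$. For small $\epsilon$ we also have $\varphi'_\epsilon>\varphi+1$ on $\epsilon B(\lambda_i+\eta)$. On $U$, replace $\varphi$ by a regularized maximum of $\varphi$ and $\varphi'_\epsilon$. This gives $\Omega_J$, and we set $\iota_J(\zeta)=\xi_i+\epsilon\zeta$.

The coordinates can be chosen smoothly in $J$ because $\M$ is contractible. So can the forms $\Theta$, by \cite{KS} and a partition of unity. Each of the other parameters need only be small or large enough, locally uniformly in $J$. They can therefore be taken to be smooth functions on $\M_\lambda$.
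\end{proof}

The symplectic blowup of $(X,\Omega_J)$ along $\iota_J$ is given by a taming form on $\tilde X_J$ in the class $[\tilde\omega]$; see \cite{MP}. So we may use these forms to define the monodromy.

Moser's argument gives isotopies $\psi_{J,t}$ of $X$, starting at the identity, such that
\[
\psi_{J,t}^*\bigl((1-t)\omega+t\Omega_J\bigr)=\omega .
\]
After composing with translations, they fix $0$. Put $J^\sharp=\psi_{J,1}^*J$ and $\iota_J^\sharp=\psi_{J,1}^{-1}\circ\iota_J$. The structures $\psi_{J,t}^*J$ all lie in $\J$. So the map $J\mapsto J^\sharp$ is homotopic to the inclusion $\M_\lambda\to\J$. We identify $(\tilde X,\tilde\omega)$ with the blowup of $(X,\omega)$ along $\iota^\sharp_{J_0}$.

Let $B\subset X$ be the image under $\iota^\sharp_{J_0}$ of the largest ball $B(\lambda)$; its centre is $0$. Let $\J_B$ be the contractible space of $\omega$-tame structures that are standard on $B$. For such a structure, a closed holomorphic curve through $0$ has area at least $\lambda$ inside $B$, and positive area outside. Hence $\J_B\subset\J$. Since $J_0^\sharp\in\J_B$, the path $\psi_{J_0,t}^*J_0$ gives an identification
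\[
\Pi:=\pi_1(\J,J_0)=\pi_1(\J,J_0^\sharp),
\]
and the second group may be computed with the whole of $\J_B$ as base point.

Let $\Symp(X,B)$ be the group of symplectomorphisms of $(X,\omega)$ that act trivially on $L$ and are unitary near $B$. It preserves $\J$ and $\J_B$, so $\pi_0\Symp(X,B)$ acts on $\Pi$.

\begin{lemma}\label{l:action}
There is a homomorphism $K\to\pi_0\Symp(X,B)$ with the following property. For each $\gamma\in\pi_1(\M_\lambda,J_0)$, some element of $K$ acts on $\Pi$ as conjugation by $\gamma$.
\end{lemma}
\begin{proof}
We use \cite[Lemmas 2.3 and 2.4]{LP}. Suppose that the exceptional class of a symplectic blowup is represented by no cusp-curve, for any tame structure. These lemmas then say that blowing up is a homotopy equivalence from the group of symplectomorphisms that are unitary near the ball to the group of symplectomorphisms of the blowup that preserve the exceptional class.

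The hypothesis holds for $e_r$. Indeed, all spherical classes of $\tilde X$ lie in the span of the $e_i$. A cusp-curve of class $e_r$ has a component that covers a simple sphere with $c_1\ge1$. By adjunction this sphere has square at least $-1$, so its class is some $e_i$. Its area is then at least $\lambda_r$, which leaves no room for other components. We may therefore blow down the last sphere and forget its ball. Repeating this, and keeping only the ball $B$ at the final step, gives the homomorphism.

Let $\gamma=\{J_s\}$. Choose a Hamiltonian isotopy $\phi_s$ of $X$, starting at the identity, such that $\phi_s\circ\iota^\sharp_{J_0}=\iota^\sharp_{J_s}$ near the balls. It trivializes the family of blowups over $[0,1]$. So $\phi_1$ induces the monodromy of $\gamma$, or its inverse, depending on conventions. In particular it induces an element of $K$, whose image in $\pi_0\Symp(X,B)$ is $[\phi_1]$.

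Each $\phi_s$ fixes $0$ and so preserves $\J$. Hence $\phi_1$ acts on $\Pi$ as conjugation by the class of the path $\phi_{s*}J_0^\sharp$, or by its inverse. Both $\phi_{s*}J_0^\sharp$ and $J_s^\sharp$ lie in the contractible set $\phi_{s*}\J_B$. So this path represents $\gamma$, and either $\phi_1$ or $\phi_1^{-1}$ is the required element.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

By Lemmas \ref{l:onto} and \ref{l:action}, we can choose $\gamma_\delta\in\pi_1(\M_\lambda,J_0)$ with $P_*\gamma_\delta=t_\delta$, and $\phi_\delta\in K$ acting on $\Pi$ as conjugation by $\gamma_\delta$. Define $j\colon F_\Delta\to K$ by $j(t_\delta)=\phi_\delta$, and let $F$ be its image.

\smallskip
\emph{Suppose that $\kappa$ is rational.} Then $\J'=\J$, and we have $\rho\colon\Pi\to F_\Delta$. By Lemma \ref{l:linear}, $\rho(\gamma_\delta)=t_\delta$. Let $\phi\in K$. Apply Lemma \ref{l:inv} to a wedge of finitely many loops. It gives $g\in F_\Delta$ such that
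\begin{equation}\label{conj}
\rho(\phi_*\gamma)=g\,\rho(\gamma)\,g^{-1}
\end{equation}
for each of these loops $\gamma$. If two of the $\gamma_\delta$ are among them, then $g$ is determined by those two, since two basis elements of a free group have trivial common centralizer. So a single element $g=g(\phi)$ satisfies \eqref{conj} for all $\gamma\in\Pi$. By uniqueness, $g\colon K\to F_\Delta$ is a homomorphism and $g(\phi_\delta)=t_\delta$. Thus $g\circ j$ is the identity. This proves that $F$ is free of infinite rank and that (b) holds. Part (a) follows from (b).

\smallskip
\emph{Suppose that $\kappa$ is irrational.} Fix a prime $p$ and a finite set $Q\subset\Delta$ with at least two elements. The group $G$ is a non-abelian free pro-$p$ group, so it is compact and has trivial centre. Choose fibred forms $\omega_n\to\omega$, and let $\rho_n$ be the homomorphisms of \S\,\ref{s:rho} for $\omega'=\omega_n$.

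Any given loop or homotopy in $\J$ is tamed by $\omega_n$ for all large $n$. Taking the limit of the $\rho_n$ along a non-principal ultrafilter therefore defines a homomorphism
\[
\rho\colon\Pi\longrightarrow G .
\]
By Lemma \ref{l:linear}, $\rho(\gamma_\delta)$ is the image of $t_\delta$. In particular $\rho$ has dense image.

Let $\phi\in K$ and take finitely many elements of $\Pi$. For large $n$, Lemma \ref{l:inv} gives $g_n\in G$ that satisfies \eqref{conj} for $\rho_n$ and these elements. The limit of the $g_n$ along the ultrafilter satisfies it for $\rho$. By compactness of $G$, some $g=g_Q(\phi)$ satisfies \eqref{conj} for all $\gamma\in\Pi$. It is unique, because $\rho$ has dense image and $G$ has trivial centre. Hence $g_Q\colon K\to G$ is a homomorphism, and $g_Q\circ j$ is the natural map
\[
F_\Delta\longrightarrow F_Q\longrightarrow G .
\]
A nontrivial element of $F_\Delta$ survives in some $F_Q$, and $F_Q\to G$ is injective because free groups are residually finite $p$-groups. So $j$ is injective, and $F$ is free of infinite rank.

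Finally, let $f\colon F\to N$ be a homomorphism to a finite nilpotent group. Since $N$ is the product of its Sylow subgroups, we may assume that it is a $p$-group. For each finite $Q$ as above there is a homomorphism $G\to N$ that sends $t_\delta$ to $f(\phi_\delta)$ for all $\delta\in Q$. Its composition with $g_Q$ is a homomorphism $K\to N$ that agrees with $f$ on these $\phi_\delta$. The set $\operatorname{Hom}(K,N)$ is closed in the compact space $N^K$. So some homomorphism $K\to N$ agrees with $f$ on every $\phi_\delta$. This proves (a). \qed

\end{document}
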